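\documentclass[a4paper,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}
\numberwithin{Lemma}{section}

\newcommand{\EEE}{\mathcal{E}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\tR}{\widetilde{\mathcal{R}}}
\newcommand{\tF}{\widetilde F}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\FA}{\mathfrak{A}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fu}{\mathfrak{u}}
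\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bcr}{B^+_{\mathrm{cris}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\title{Local Hecke orbits of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The automorphism group of a $p$-divisible group acts on its universal
deformation space in characteristic $p$. We determine the dimension of the
closure of any orbit of any subgroup of maximal rank, for all Newton polygons,
with or without a principal polarisation. The orbit is dense in its central
leaf unless this is prevented by subgroups that deform along with the point.
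The proof expresses the dimension through an infinitesimal monodromy group,
which is then computed by means of overconvergent hulls.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a $p$-divisible group of height $h$ over an algebraically closed
field $k$ of characteristic $p$, and let $\GGG$ be its universal deformation in
characteristic $p$, with base $\Def(G)=\Spf R$. The group $\Aut(G)$ acts on
$\Def(G)$ without changing the isomorphism classes of the fibres of $\GGG$. So
every orbit lies in a central leaf, and the local Hecke orbit problem is to find
its Zariski closure. We treat at the same time the \emph{polarised case}, where
$G$ carries a principal quasi-polarisation $\lambda$, and only automorphisms and
deformations of $(G,\lambda)$ are considered.

Let $C\supset k$ be an algebraically closed field, complete for a non-trivial
real valuation $v$, with valuation ring $O$ and residue field $k$. We fix a
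point $z\in\Def(G)(O)$ and a closed subgroup $\Gamma\subseteq\Aut(G)$. Every
prime ideal of $R$ is the kernel of some such point. The \emph{orbit closure}
$Y$ is the smallest germ at $z$ of an analytic subset of the open polydisc
$\Def(G)_C$ that contains the orbit of $z$ under an open subgroup of $\Gamma$.
We say that $\Gamma$ has \emph{maximal rank} if its Zariski closure in the
reductive $\QQ_p$-group $J$ of self-quasi-isogenies of $G$, or of $(G,\lambda)$,
contains a maximal torus of $J$.

Let $X$ be the fibre of $\GGG_z$ over $C$ and let $D(X)$ be its covariant
isocrystal. Let $\Fg$ be $\End D(X)$, or its symplectic subalgebra in the
polarised case, and let $\Fu\subset\Fg$ be the part with negative slopes. For an
isocrystal $\Fb$ we denote by $\delta(\Fb)$ the negative of the sum of its
slopes. The central leaf through $z$ has dimension $\delta(\Fu)$.

A $p$-divisible subgroup $H_0\subseteq G^m$ \emph{lifts to $z$} if there are an
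isogeny $H\to H_0$, a point $\HHH\in\Def(H)(O)$, and a homomorphism
$\HHH\to\GGG_z^m$ which coincides with $H\to G^m$ modulo some element of the
maximal ideal of $O$. A lift defines a subisocrystal of $D(X)^m$. Let
$\Fh_z\subseteq\Fg$ be the common stabiliser of these subisocrystals, for all
$m$ and all $H_0$ which lift to $z$ and are stable under an open subgroup of
$\Gamma$.

\begin{Thm}\label{Th1}
Assume that $\Gamma$ has maximal rank.

i) The orbit closure $Y$ is smooth of dimension $\delta(\Fu\cap\Fh_z)$. Its
formal completion lies in the central leaf through $z$ and is equal to this leaf
if and only if $\Fu\subseteq\Fh_z$.

ii) If $\Gamma$ is open and no subgroup of $G$ given by a proper non-zero sum of
isoclinic components lifts to $z$, then the formal completion of $Y$ is the
central leaf.
\end{Thm}

There is no restriction on $p$ or on the Newton polygons of $G$ and $X$. A
$\Gamma$-stable closed subset of $\Spec R$ which contains $z$ contains $Y$, so it
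contains the leaf through $z$ as soon as $\Fu\subseteq\Fh_z$.

Subgroups of maximal rank are the ones that occur on the moduli space of
principally polarised abelian varieties. Let $k=\bar{\mathbb F}_p$ and let $G$
come from such a variety. By Tate's theorem its prime-to-$p$
self-quasi-isogenies preserving the polarisation are dense in a subgroup
$\Gamma$ of maximal rank, which in general is not open. They move $z$ within its
prime-to-$p$ Hecke orbit. Thus an arbitrarily small piece of that Hecke orbit is
already Zariski dense in a germ of dimension $\delta(\Fu\cap\Fh_z)$.

The action of these local stabilisers is a basic tool in the work of Chai and
Oort on Hecke orbits, beginning with \cite{Ch95}. Its closed invariant subsets
have been understood in two situations. Inside the leaf of $G$ itself, where the
Newton polygon is constant, there are the rigidity theorems \cite{Ch08,CO}, which
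allow more general groups $\Gamma$ than ours. They enter the proof of the global
Hecke orbit conjecture in \cite{DvH}; see also \cite{Gra}. For one-dimensional
formal groups and open $\Gamma$, Chai \cite{Ch96} asked whether the height strata
are the only invariant subvarieties. This was recently proved in \cite{OAI}; see
also \cite{Ma}. In characteristic $p$ it is the one-dimensional case of part ii).
None of these results is used here.

Our starting point was Lau's theorem \cite{Lau} that the Galois action on the
Tate modules of $\GGG$ is as large as possible. We need a counterpart for the
inseparable part of the monodromy. Since $Y$ has a dense orbit, all invariants of
$\GGG$ on $Y$ are constant. This forces the descent datum of $\GGG$ along the
perfection of the function field of $Y$ to be a group, whose Lie algebra $\Fa$
satisfies $\delta(\Fa)=\dim Y$. The principle is that of Gromov's theorem on
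geometric structures with a dense orbit \cite{Gro}, and the description of such
groups by isocrystals is due to \cite{CS,Kim,DvH}. To bound $\Fa$ from below we
adapt to small polydiscs the overconvergent hulls of de Jong \cite{dJ} and
Tsuzuki \cite{Ts}, and the way D'Addezio \cite{DA} deduces parabolicity from
them. The role of a global monodromy group is taken over by $\Gamma$.

After some preparations in sections \ref{SecLeaf} and \ref{SecDieu}, Theorem
\ref{Th1} is proved in section \ref{SecRed}. The two monodromy statements and a
lifting lemma which it requires are established in sections \ref{SecInf} to
\ref{SecLift}. These hold for every closed subgroup $\Gamma$, but we compute
$\Fa$ only when the rank is maximal.

\section{Central leaves and orbit closures}\label{SecLeaf}

We use the following result of Oort; see \cite{Oo04}, sections 2 and 3, and
\cite{Oo09}, as well as \cite{CS,Kim}.

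\begin{Thm}\label{ThO}
In the spectrum of the universal deformation ring of $X$ over $C$, polarised or
not, the points whose geometric fibre is isomorphic to $X$ form a closed subset.
With its reduced structure it is formally smooth of dimension $\delta(\Fu)$.
\end{Thm}

This subset is the central leaf. The Kodaira--Spencer homomorphism of $\GGG$ is
bijective (\cite{Lau}, section 5), so the completion of $\Def(G)_C$ at $z$ is
$\Def(X)$.

We may always replace $\Gamma$ by an open subgroup, since this does not affect
$Y$.

\begin{Lemma}\label{LeDisc}
After shrinking $\Gamma$, the germ $Y$ is represented by a $\Gamma$-stable closed
polydisc $\Sp A$ with $A=C\langle x_1,\dots,x_n\rangle$ and origin $z$, such that
$v(\gamma x_i-x_i)>0$ for the Gauss valuation and all $\gamma\in\Gamma$. The
orbit of $z$ is Zariski dense in $\Spec A$, and $\Quot(A)^\Gamma=C$.
\end{Lemma}

\begin{proof}
By the rigidity of quasi-isogenies, each quotient $R/\Fm_R^j$ is fixed by an open
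subgroup. So small subgroups move the points of a given closed polydisc in
$\Def(G)_C$ uniformly little. The germs of functions that vanish on the orbit of
some open subgroup form a finitely generated ideal. Hence, for a small polydisc
around $z$ and small $\Gamma$, the Zariski closure of $\Gamma z$ in this polydisc
represents $Y$. Its singular locus is closed, nowhere dense and $\Gamma$-stable,
so it does not contain $z$. Shrinking again gives $A$. The orbit remains dense by
the minimality of $Y$.

If $f/g$ is invariant, choose $y\in\Gamma z$ with $g(y)\ne0$. Then $g(y)f-f(y)g$
vanishes on the orbit, so $f/g$ is constant.
\end{proof}

\begin{Lemma}\label{LeRig}
Let $a,b:A\to S$ be homomorphisms of $C$-algebras which agree modulo a nilpotent
ideal $I$. If the identity of $a^*\GGG$ over $S/I$ lifts to an isomorphism
$a^*\GGG\cong b^*\GGG$, then $a=b$.
\end{Lemma}

\begin{proof}
We may assume that $I^2=0$. Then $a-b$ is a derivation which kills the image of
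the Kodaira--Spencer homomorphism of $\GGG_A$. The latter is surjective because
$\Omega_R\otimes_RA\to\Omega_A$ is surjective.
\end{proof}

The locus where a given homomorphism of special fibres deforms is a closed formal
subscheme (\cite{RZ}, Proposition 2.9). Therefore endomorphisms and polarisations
which are preserved by $\Gamma$ and deform to $z$ also deform over
$A^\circ=O\langle x_1,\dots,x_n\rangle$.

\section{Dieudonn\'e modules on polydiscs}\label{SecDieu}

Let $A=C\langle x_1,\dots,x_n\rangle$ with $n\ge0$, and let $R\to A^\circ$ be a
continuous homomorphism whose value at the origin is $z$. Choose $\varpi\ne0$ in
the maximal ideal of $O$ such that $\Fm_R$ maps into $\varpi A^\circ$. Let
$K=\Quot(A)$, let $F$ be its completion for the Gauss valuation, and let $\tF$ be
the completed perfection of $F$.

Put $\tE=W(\tF)[1/p]$, with Frobenius $\varphi$. For $f=\sum p^j[a_j]$ and $r>0$
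let
$$
w_r(f)=\inf_j\,(v(a_j)+rj).
$$
The elements with $v(a_j)+rj\to\infty$ for some $r$ form a field $\tE^\dagger$.
The Robba ring $\tR$ is the union over $r_0$ of the completions with respect to
all $w_r$ with $r\ge r_0$. It is a B\'ezout domain whose units are the non-zero
elements of $\tE^\dagger$ (\cite{KL}, section 4.2). It follows that $\tE^\dagger$
is algebraically closed in $\KKK=\Quot(\tR)$. We write $\bF$ for a completed
algebraic closure of $F$, and $\bE^\dagger\subset\bE$ for the analogous fields
formed with $\bF$.

Let $\FA^\circ$ and $\FA$ be the $(p,[\varpi])$-adic completions of
$W(O)[x_1,\dots,x_n]$ and of its localisation at the kernel of the map to
$k[x_1,\dots,x_n]$. They lift $A^\circ$ and $O_F$, and we embed them into
$W(O_{\tF})$ by $x_i\mapsto[x_i]$. Let $\EEE\subset\tE$ be the $p$-adic
completion of $\FA[1/[\varpi]]$ with $p$ inverted, and let
$\EEE^\dagger=\EEE\cap\tE^\dagger$.

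The monomials $x^\alpha$ with exponents in $\ZZ[1/p]\cap[0,1)$ are an orthonormal
basis of $\tF$ over $F$. So their Teichm\"uller lifts are a topological basis of
$W(O_{\tF})$ over $\FA$. The coefficient of $1$ defines an $\EEE$-linear
retraction $\pi:\tE\to\EEE$. Every $f\in\tE$ can be written
$$
f=\sum p^j[c_j]u_j,\qquad c_j\in C,\quad u_j\in W(O_{\tF}),\quad
v(c_j)+rj\ge w_r(f).
$$
Hence $\pi$ does not decrease $w_r$, and for $f\in\EEE$ we can take $u_j\in\FA$.
This has two consequences.

First, $\EEE$ and $\tE^\dagger$ are linearly disjoint over $\EEE^\dagger$: apply
$\pi$ to a linear relation in which one coefficient is $1$. Second, the divided
derivatives $\partial^{[\beta]}$ with respect to $x_1,\dots,x_n$, which are
$W(O)$-linear endomorphisms of $\FA$, do not decrease $w_r$. They act on
$\EEE^\dagger$ and on its closure $\RRR$ in $\tR$.

Let $M$ be the value on $\FA^\circ$ of the covariant Dieudonn\'e crystal of
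$\GGG$, with connection $\nabla$ and Frobenius $\Phi$, normalised to have slopes
in $[0,1]$. Let $D=D(G)$, and let $B^+\subset\RRR$ be the completion of
$\FA^\circ[1/p]$ for all $w_r$. Since $\GGG$ is constant modulo $\varpi$, the
module $M/[\varpi]M$ is constant, compatibly with $\Phi$ and $\nabla$. Let $s_0$
be any lift to $M$ of this trivialisation. Two consecutive terms of the sequence
$\Phi^js_0\Phi^{-j}$ differ by a multiple of $p^{-j-1}[\varpi]^{p^j}$, so it
converges to an isomorphism
$$
s:D\otimes B^+\cong M\otimes B^+
$$
which is independent of $s_0$. This is Dwork's trick. The isomorphism $s$
commutes with $\Phi$, is horizontal, and is functorial for homomorphisms that
deform. It agrees with the isomorphism of crystals given by the trivialisation of
$\GGG$ modulo $\varpi$. In the situation of Lemma \ref{LeDisc}, the action of
$\gamma\in\Gamma$ on $M\otimes\tR$ corresponds to $\gamma\otimes\gamma$ on
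$D\otimes\tR$.

\begin{Lemma}\label{LeLift}
Let $H_0\subseteq G^m$ be a $p$-divisible subgroup with isocrystal $U$. If the
subspace $s(U\otimes\KKK)$ of $M^m\otimes\KKK$ is defined over $\tE^\dagger$,
then $H_0$ lifts to $z$. The lift can be chosen to be a closed immersion over
$C$.
\end{Lemma}

The proof is deferred to section \ref{SecLift}. If $H_0$ lifts to $z$, then for
$n=0$ the space $s(U\otimes\KKK)$ is the image of the lift. So the lemma shows
that any lift can be replaced by one which is a closed immersion over $C$,
without changing its image in $D(X)^m$.

\section{Reduction to monodromy}\label{SecRed}

Let $f_i:H_i\to G^{m_i}$, for $1\le i\le t$, be lifts to $z$ of subgroups which
are stable under an open subgroup of $\Gamma$. We allow $t=0$, and we assume that
the lifts are closed immersions over $C$. After shrinking, $\Gamma$ acts on each
$H_i$ and hence on
$$
G^+=G\times H_1\times\dots\times H_t.
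$$
The lifts define a point $z^+$ of $\Def(G^+)$ with generic fibre $X^+$. Let
$Y^+=\Sp A$ be its orbit closure as in Lemma \ref{LeDisc}, let $n=\dim Y^+$, and
let $\GGG^+$ be the $p$-divisible group over $A^\circ$. The product
decomposition, the $f_i$, and $\lambda$ all deform over $A^\circ$. We call them
the \emph{extra structure}. The notation of section \ref{SecDieu} is applied to
the factor $\GGG$ of $\GGG^+$. We write $\Fg_M\subseteq\End(M)[1/p]$ and
$\Fg_D\subseteq\End(D)$ for the analogues of $\Fg$.

Let $\Omega\subset\bF$ be the algebraic closure of $K$. Let $\nu\in\End D(X)$ be
the operator which multiplies each isoclinic component by its slope.

\begin{Prop}\label{Pr1}
There are an isomorphism $\tau:X^+_\Omega\cong\GGG^+_\Omega$ respecting the extra
structure and a $\Phi$-stable Lie subalgebra $\Fa\subseteq\Fu$ stabilising the
images of all $f_i$, with the following properties.

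i) We have $n=\delta(\Fa)$.

ii) Let $N$ be the span of $\nu$ and $\Fa$. Then $\tau$ carries $N\otimes\bE$ to
a subspace of $\End(M)\otimes\bE$ which is defined over $\EEE$, is stable under
$\Phi$ and $\nabla$, and over $\tE$ is stable under $\Gamma$.
\end{Prop}

\begin{Prop}\label{Pr2}
There is a $\Phi$-stable Lie subalgebra $\Fh\subseteq\Fg_M\otimes\tE^\dagger$
with the following properties.

i) Over $\bE$ we have $\Fu\cap\tau^{-1}\Fh\tau\subseteq\Fa$.

ii) The algebra $\Fh'=s^{-1}(\Fh\otimes\KKK)s\subseteq\Fg_D\otimes\KKK$ contains
the Lie algebra of the Zariski closure of $\Gamma$.
\end{Prop}

These propositions are proved in sections \ref{SecInf} and \ref{SecHull}.

\begin{Lemma}\label{LeDim}
We have $\dim Y=n$.
\end{Lemma}

\begin{proof}
Consider a formal arc $A\to C[[u]]$ through $z^+$ in the fibre of
$Y^+\to\Def(G)_C$ over $z$. Along the arc $\GGG$ is constant, and the deformation
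of each $H_i$ is a $p$-divisible subgroup of $X^{m_i}$. Over an algebraically
closed extension of $C$ such subgroups correspond to subisocrystals, so they are
defined over $C$. By flatness $\GGG^+$ is constant along the arc, and then the
arc is constant by Lemma \ref{LeRig}.

Thus $z^+$ is isolated in its fibre, and the local ring of $Y^+$ at $z^+$ is
finite over that of $\Def(G)_C$ at $z$. By definition the kernel of this
homomorphism is the ideal of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
The germ $Y$ is smooth by Lemma \ref{LeDisc}. By Proposition \ref{Pr1} with $t=0$
its geometric generic fibre is isomorphic to $X$, so its completion lies in the
leaf. In view of Theorem \ref{ThO} and Lemma \ref{LeDim}, part i) follows if we
show that $\Fa=\Fu\cap\Fh_z$ for a suitable choice of the $f_i$.

We may assume that the Zariski closure of $\Gamma$ is connected. Let $T$ be a
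maximal torus of $J$ contained in it. The torus $T$ has $h$ distinct weights
$\chi_1,\dots,\chi_h$ on $D$, defined over a finite extension $E$ of $\QQ_p$ of
some degree $m$. For $I\subseteq\{1,\dots,h\}$ let $U_I$ be the sum of the
corresponding weight spaces in $D\otimes_{\QQ_p}E\cong D^m$. This is the
isocrystal of a subgroup $G_I\subseteq G^m$. We choose the $f_i$ so that $\Fh_z$
is the stabiliser of their images, and so that they include a lift of each $G_I$
which is $\Gamma$-stable and lifts to $z$. Then $\Fa\subseteq\Fu\cap\Fh_z$.

The algebra $\Fh'$ contains $\Lie T$. Over each factor field of $\KKK\otimes E$
it is therefore the sum of $\Lie T$ and some root spaces. Since $W(k)[1/p]$ is
algebraically closed in $\KKK$, these factors correspond to those of
$W(k)[1/p]\otimes E$, which are permuted transitively by $\varphi$. As $\Fh'$ is
$\Phi$-stable, the same roots occur in all factors.

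Write $i\to j$ if $i=j$ or if $\chi_j-\chi_i$ is one of these roots. For both the
linear and the symplectic group the roots are exactly the differences of distinct
weights, so this relation is transitive. Consequently $\Fh'$ is the stabiliser in
$\Fg_D\otimes\KKK$ of those $U_I$ for which $I$ is closed under $\to$.

Let $I$ be such a set. Then $U_I$ is $\Gamma$-stable by Proposition \ref{Pr2}
ii). Over an algebraic closure of $\KKK$ only finitely many subspaces of
$M\otimes E$ are stable under $\Fh$ and $E$, and $s(U_I)$ is one of them. So
$s(U_I\otimes\KKK)$ is defined over the algebraic closure of $\tE^\dagger$ in
$\KKK$, which is $\tE^\dagger$. By Lemma \ref{LeLift} the group $G_I$ lifts to
$z$. Hence it is the image of some $f_i$, and $s(U_I)$ is the image of $f_i$ in
$M^m\otimes\KKK$.

Thus $\Fh$ is the stabiliser of the images of some of the $f_i$. Since $\tau$
respects these images, we get $\Fh_z\subseteq\tau^{-1}\Fh\tau$. Proposition
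\ref{Pr2} i) now gives $\Fu\cap\Fh_z\subseteq\Fa$, which proves i).

If $\Gamma$ is open then $\Fh'$ contains the slope zero part of $\Fg_D$, whose
invariant subspaces in $D$ are the sums of isoclinic components. If
$\Fh'\ne\Fg_D\otimes\KKK$, the description above shows that $\Fh'$ is reducible
on $D$ over an algebraic closure of $\KKK$. So it stabilises a proper non-zero
sum of isoclinic components. The same argument as for $U_I$ shows that this sum
lifts to $z$. Under the hypothesis of ii) we therefore have
$\Fh=\Fg_M\otimes\tE^\dagger$, and $\Fa=\Fu$.
\end{proof}

\begin{Example}
Let $G$ be ordinary, let $\Gamma$ be the diagonal torus, and let $q_{ij}$ be the
Serre--Tate coordinates of $z$. Then $\Fu\cap\Fh_z$ is spanned by the root spaces
with $q_{ij}\ne1$, and $Y$ is the germ of the corresponding coordinate subtorus.
The congruence in the definition of a lift is essential here, because the
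connected-\'etale sequence of $\GGG_z$ always splits over the perfect ring $O$.
\end{Example}

\section{Infinitesimal monodromy}\label{SecInf}

This section contains the proof of Proposition \ref{Pr1}.

For each $j$ the isomorphisms $X^+[p^j]\cong\GGG^+[p^j]$ which respect the extra
structure form a scheme of finite type over $\Spec A$. Its image contains the
orbit, hence the generic point. By \cite{Oo04}, section 1, for $j'\gg j$ every
isomorphism of level $j'$ over $\Omega$ agrees at level $j$ with an isomorphism
of $p$-divisible groups. So the set of isomorphisms
$X^+_\Omega\cong\GGG^+_\Omega$ is non-empty, and for each $j$ it contains an
element that respects the extra structure modulo $p^j$. Since this set is
compact, $\tau$ exists.

Let $L$ be the separable closure of $K$ in $\Omega$. The $x_i$ are a $p$-basis of
$L$, so
$$
B=\Omega\otimes_L\Omega\cong
\Omega[y_1^{1/p^\infty},\dots,y_n^{1/p^\infty}]/(y_1,\dots,y_n).
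$$
Let $\underline{\Aut}$ be the affine group scheme of automorphisms of $X^+$. The
two inverse images $\tau_1,\tau_2$ of $\tau$ over $B$ give an element
$c=\tau_1^{-1}\tau_2$ of $\underline{\Aut}(B)$, that is, a morphism
$c:\Spec B\to\underline{\Aut}_\Omega$.

Let $\tG$ be the group of pairs $(\gamma,\sigma)$, where $\gamma\in\Gamma$ and
$\sigma$ is an automorphism of $\Omega$ which extends the action of $\gamma$ on
$K$. It acts semilinearly on $\GGG^+_\Omega$. Through $\tau$ it acts on
$X^+_\Omega$ by $\rho\otimes\sigma$, for a homomorphism $\rho:\tG\to\Aut(X^+)$.

\begin{Lemma}\label{LeGroup}
The morphism $c$ is an isomorphism onto $\Pi_\Omega$ for a closed subgroup
$\Pi\subseteq\underline{\Aut}$, defined over $C$ and normalised by $\rho(\tG)$.
\end{Lemma}

\begin{proof}
Let $K_1\subseteq\Omega$ be the field of definition of $\tau$ over $L$. Then
$\GGG^+$ is constant over $K_1$. We apply Lemma \ref{LeRig} to the two maps from
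$A$ to $K_1\otimes_{K_1^{p^j}}K_1$. The kernel of the multiplication is nilpotent
because $[K_1:K_1^p]\le p^n$, and we get $K\subseteq K_1^{p^j}$ for all $j$. So
$K_1=\Omega$. Since $\tau_2=\tau_1c$, the coordinates of $c$ generate $B$ over
$\Omega$, which means that $c$ is a closed immersion.

Its image is stable under $\sigma$ combined with conjugation by $\rho$. The image
of $\Aut(X^+)$ in $\Aut(X^+[p^j])$ is finite. Therefore the schematic image of
$c$ in the automorphism scheme of $X^+[p^j]$ is stable under $\sigma$ alone, for
a subgroup of finite index in $\tG$. The fixed field of such a subgroup is $C$.
Indeed, an element of $\Omega$ with finite $\tG$-orbit is algebraic over
$K^\Gamma$, and $K^\Gamma=C$ by Lemma \ref{LeDisc}. Hence the image of $c$
descends to a closed subscheme $\Pi$ over $C$, which is normalised by
$\rho(\tG)$.

For any homomorphism of $C$-algebras $a:\Omega\to S$, the map $b\mapsto c(a,b)$
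is now a bijection from the set of $b:\Omega\to S$ that agree with $a$ on $L$ to
the set $\Pi(S)$. The relations $c(a,b)c(b,b')=c(a,b')$ and $c(a,b)^{-1}=c(b,a)$
show that $\Pi$ is a subgroup.
\end{proof}

We recall the following from \cite{SW}, Theorem A, and \cite{CS}, section 4.1. An
isocrystal $\Fb$ with slopes in $[-1,0)$ determines up to isogeny a connected
$p$-divisible group $H_\Fb$ of dimension $\delta(\Fb)$. The functor
$V_\Fb=T_pH_\Fb\otimes\QQ$ satisfies
$$
V_\Fb(S)=(\Fb\otimes\Bcr(S))^{\Phi=1}
$$
for f-semiperfect rings $S$. The scheme $T_pH_\Fb$ has the same shape as
$\Spec B$, with $\delta(\Fb)$ variables. If $\Fn$ is the part of $\End D(X^+)$
with negative slopes, then $V_\Fn$ is the functor of quasi-endomorphisms of $X^+$
which vanish on the reduced base, compatibly with composition.

Since $\Fn$ is nilpotent and $c$ is trivial over the residue field of $B$, we get
an element $\log c\in V_\Fn(B)$ and a monomorphism $\log:\Pi_\Omega\to V_\Fn$.
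Let $\Fa$ be the smallest $\Phi$-stable Lie subalgebra of $\Fn$ with
$\log c\in V_\Fa(B)$. It is normalised by $\rho(\tG)$. Since $c$ respects the
extra structure, so does $\Fa$. The $f_i$ are injective on isocrystals, so $\Fa$
projects isomorphically to a subalgebra of $\Fu$ which stabilises their images.
We identify $\Fa$ with this subalgebra.

\begin{proof}[Proof of Proposition \ref{Pr1} i)]
We work over $\Omega$. Let $\Fa=\Fa_1\supseteq\Fa_2\supseteq\cdots$ be the lower
central series, and let $\Pi_j\subseteq\Pi$ be the inverse image of $V_{\Fa_j}$.
By the Campbell--Hausdorff formula, $\log$ induces a homomorphism with kernel
$\Pi_{j+1}$ from $\Pi_j$ to the Tate module of a group isogenous to
$H_{\Fa_j/\Fa_{j+1}}$. A closed subgroup of a Tate module is Cartier dual to a
quotient of a $p$-divisible group. So it is again a Tate module, and we have
$$
\Pi_j/\Pi_{j+1}\cong T_pH_{\Fb_j}
$$
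for a subisocrystal $\Fb_j\subseteq\Fa_j/\Fa_{j+1}$ and a suitable member
$H_{\Fb_j}$ of its isogeny class.

By the minimality of $\Fa$ we have $\Fb_1=\Fa_1/\Fa_2$. The commutator in $\Pi$
shows that the bracket of the universal points of $T_pH_{\Fb_1}$ and
$T_pH_{\Fb_j}$ lies in $V_{\Fb_{j+1}}$. The coordinates in $\Bcr$ of the
universal point of $T_pH_\Fb$ are linearly independent over $W(\Omega)[1/p]$,
because the smallest subspace of $\Fb$ that contains this point is $\Phi$-stable.
By the K\"unneth formula for $A_{\mathrm{cris}}$, the products of the coordinates
of the two universal points are independent as well. Hence
$[\Fb_1,\Fb_j]\subseteq\Fb_{j+1}$, and by induction $\Fb_j=\Fa_j/\Fa_{j+1}$ for
all $j$.

The cotangent complex of $\Pi=\Spec B$ at the origin is $\Omega^n[1]$, and that
of $T_pH_{\Fb_j}$ is $\Omega^{\delta(\Fb_j)}[1]$. An extension of affine group
schemes gives an exact triangle of these complexes. So
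$n=\sum_j\delta(\Fb_j)=\delta(\Fa)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr1} ii)]
The space $N$ is a $\Phi$-stable Lie algebra, normalised by $\rho(\tG)$ and by
$c=\exp(\log c)$. So its image $N'$ in $\End(M)\otimes W(\Omega)[1/p]$ is stable
under $\tG$, and the two inverse images of $N'$ over $\Bcr(B)$ coincide.

Let $\mathfrak C\subset W(\Omega)$ be the Cohen ring of $L$ which contains the
$[x_i]$; see \cite{BM}, section 1. Let $\epsilon^2=0$, and map $\mathfrak C$ to
$W(\Omega)[\epsilon]$ by $f\mapsto f+\epsilon\partial_if$. The $p$-adic
completion of $W(\Omega)[\epsilon]\otimes_{\mathfrak C}W(\Omega)$ is a divided
power thickening of $B$. Over it the two inverse images of $M$ are identified by
$1+\epsilon\nabla_{\partial_i}$. Putting $\epsilon=0$, flat descent shows that
$N'$ is defined over $\mathfrak C[1/p]$. The coefficient of $\epsilon$ then shows
that it is horizontal.

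Since $\tG$ contains $\Gal(L/K)$, the space $N'$ descends to the Cohen ring of
$K$ with $p$ inverted, which is contained in $\EEE$. The stability under $\tG$
gives the stability under $\Gamma$.
\end{proof}

\section{Overconvergent hulls}\label{SecHull}

We turn to Proposition \ref{Pr2}. Let $V=\Lambda^{\dim N}\End(M)$, and let
$\ell\subseteq V\otimes\EEE$ be the determinant of the subspace in Proposition
\ref{Pr1} ii). Write a generator of $\ell$ as $\sum g_jv_j$, where
$v_j\in V\otimes\EEE^\dagger$ and the $g_j\in\EEE$ are linearly independent over
$\EEE^\dagger$. Let $V'\subseteq V\otimes\EEE^\dagger$ be the span of the $v_j$.
Since $\ell$ is horizontal, $\sum g_j\nabla v_j$ has coefficients in
$V'\otimes\EEE$. So $V'$ is horizontal.

By linear disjointness, $V'\otimes\tE^\dagger$ is the smallest subspace of
$V\otimes\tE^\dagger$ which contains $\ell$ after extension of scalars. It is
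therefore stable under $\Phi$ and $\Gamma$. The smallest such subspace over
$\bE^\dagger$ is Galois stable, and the Galois invariants of $\bF$ are $\tF$. So
it is equal to $V'\otimes\bE^\dagger$.

We define $\Fh$ to be the stabiliser of $V'$ in $\Fg_M\otimes\tE^\dagger$. The
following is a version of \cite{dJ}, Corollary 8.2.

\begin{Lemma}\label{LeSlope}
The line $\ell\otimes\bE$ is the isoclinic component of smallest slope of
$V'\otimes\bE$.
\end{Lemma}

\begin{proof}
Let $\mu$ be the smallest slope, and choose $a>0$ with $a\mu\in\ZZ$. The
solutions of $p^{a\mu}\Phi^a\psi=\psi$ in the dual of $V'\otimes\bE$ form a
$\QQ_{p^a}$-vector space $\Psi$, whose dimension is the multiplicity of $\mu$.

We claim that each $\psi\in\Psi$ is defined over $\bE^\dagger$. The inverse of
$p^{a\mu}\Phi^a$ has non-negative slopes on the dual, so it preserves a lattice.
By density this lattice has a basis defined over $\bE^\dagger$. In this basis
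$\psi=Q\varphi^{-a}(\psi)$ for an integral matrix $Q$ with $w_r(Q)>-\infty$ for
some $r$. We may assume that $\psi$ is integral. Let $w_{r,j}$ be defined like
$w_r$, using only the terms of index at most $j$. Then
$$
w_{r,j}(\psi)\ge w_r(Q)+p^{-a}w_{r,j}(\psi).
$$
So $w_{r,j}(\psi)$ is bounded below independently of $j$, which proves the claim.

Let $e$ be a generator of $\ell\otimes\bE$ with $\Phi e=p^de$. By the claim and
the minimality of $V'$, the map $\psi\mapsto\psi(e)$ is injective on $\Psi$.
Since $\varphi^a(\psi(e))=p^{a(d-\mu)}\psi(e)$, we get $d=\mu$ and
$\psi(e)\in\QQ_{p^a}$. Thus $\Psi$ has dimension one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr2}]
The space $\Fu\cap\tau^{-1}\Fh\tau$ is $\Phi$-stable, so it is spanned by
elements $\xi$ of pure slope $\mu<0$. Such an element preserves $V'$ and lowers
slopes. By Lemma \ref{LeSlope} it kills $\ell$, so it normalises $N$. Hence
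$\mu\xi=[\nu,\xi]$ lies in $N$, and $\xi\in\Fa$. This proves i).

For ii) we use $s$ to regard $V'\otimes\KKK$ as a subspace of
$\Lambda^{\dim N}\End(D)\otimes\KKK$. Its Pl\"ucker vector $P$ with respect to a
basis of $D$ can be taken with coordinates in $\RRR$. Since $V'$ and $s$ are
horizontal, all derivatives $\partial^{[\beta]}P$ are proportional to $P$.

For $\gamma\in\Gamma$ and $f\in\RRR$ we have Taylor's formula
$$
\gamma(f)=\sum_\beta\partial^{[\beta]}(f)\prod_i([\gamma x_i]-[x_i])^{\beta_i}.
$$
Indeed, the series converges because $w_r([\gamma x_i]-[x_i])>0$ and the
$\partial^{[\beta]}$ do not decrease $w_r$. Both sides are continuous
homomorphisms of $W(O)$-algebras which agree on the $x_i$. So they agree on
$\FA$, and then on $\RRR$.

It follows that applying $\gamma$ to the coordinates of $P$ gives a vector
proportional to $P$. In other words, $V'\otimes\KKK$ is stable under
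$1\otimes\gamma$. It is also stable under $\gamma\otimes\gamma$, hence under the
linear map $\gamma\otimes1$. So it is stable under the Zariski closure of
$\Gamma$ and under its Lie algebra.
\end{proof}

\section{Lifting of subgroups}\label{SecLift}

\begin{proof}[Proof of Lemma \ref{LeLift}]
Let $e_0$ be a generator of $\det U$ with $\Phi e_0=p^de_0$. The vector $s(e_0)$
has coordinates in $B^+$ and is unimodular. By assumption it is the product of an
element of $\tR$ and a vector over $\tE^\dagger$. That element must be a unit, so
the coordinates of $s(e_0)$ lie in $\tE^\dagger$. Hence there is an integer $b$
with $w_r(p^bs(e_0))\ge0$ for all large $r$.

Evaluation at the origin does not decrease $w_r$. Let $e$ be the value of
$s(e_0)$ at the origin. For an element of $B^+$ the function $r\mapsto w_r$ is
concave with non-negative limit at $r=0$, so $w_r(p^be)\ge0$ for all $r>0$. By
\cite{FF}, section 1.10, the coordinates of $p^be$ lie in $W(O)$. If $M_z$
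denotes the Dieudonn\'e module of $\GGG_z$ over $W(O)$, then $e$ is a
decomposable eigenvector of $\Phi$ in an exterior power of $M_z^m[1/p]$. It
reduces to $e_0$ over $W(k)[1/p]$.

The coordinates of $e$ generate a $\varphi$-stable ideal of $W(O)[1/p]$, and we
claim that this is the unit ideal. It contains an element $f\in W(O)$ which is
not divisible by $p$ and has non-zero image in $W(k)$. We can write
$f=[\varpi']g+p^lu$ with a unit $u$ and $v(\varpi')>0$. Since $f$ is congruent
modulo $p$ to a non-zero Teichm\"uller element, $[\varpi']^{p^j}$ lies in
$(f,p^{l+1})$ for large $j$. Then $\varphi^j(f)$ is congruent modulo $f$ to the
product of $p^l$ and a unit, which proves the claim.

So $e$ defines a $\Phi$-stable direct summand of $M_z^m[1/p]$. Let $M'$ be its
intersection with $M_z^m$. The local ring of $W(O)$ at $(p)$ is a discrete
valuation ring. Thus $M'$ is the module of sections of a subbundle over the
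punctured spectrum of $W(O)$, and it is finite free by \cite{BMS}, Lemma 4.6. It
is stable under $\Phi$ and $p\Phi^{-1}$. By Dieudonn\'e theory over perfect
valuation rings \cite{Ber}, the inclusion of $M'$ comes from a homomorphism
$\HHH\to\GGG_z^m$. This is a closed immersion over $C$ because $M'$ is saturated.

After inverting $p$, the map $s$ identifies the crystals of $H_0$ and $\HHH$ over
$O/\varpi$. By \cite{SW}, Theorem A, it comes from a quasi-isogeny $H_0\to\HHH$
over $O/\varpi$ which is compatible with the maps to $G^m$. A multiple of it is
an isogeny. Its kernel is a point of a $k$-scheme of finite type, so it becomes
constant modulo some element $\varpi''$ of the maximal ideal of $O$. Modulo
$\varpi''$ the group $\HHH$ is then constant, say equal to $H$, and
$\HHH\to\GGG_z^m$ is a constant homomorphism $H\to G^m$ with finite kernel and
image $H_0$. This is a lift of $H_0$ to $z$.
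\end{proof}

\end{document}
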